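\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\ov}{\overline}
\newcommand{\pd}{\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\var}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\title{A local embedding theorem for weakly pseudoconvex CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Kuranishi and Akahori, a strongly pseudoconvex CR manifold of dimension at least seven is locally a real hypersurface in a complex Euclidean space. We prove two embedding theorems in these dimensions which allow the Levi form to degenerate in any number of directions. The first solves the local embedding problem at every point of finite D'Angelo type of a pseudoconvex CR manifold. The second is more general and assumes only a form of Catlin's property $(P)$. The proof combines a weighted homotopy formula with a Nash-Moser iteration, and it needs no subelliptic estimate.
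\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Let $M$ be a manifold of dimension $2n-1$. A {\it CR structure} on $M$ is a subbundle $T^{1,0}M$ of $TM\otimes\cc$ of rank $n-1$ which meets its conjugate $T^{0,1}M$ only in the zero section, and whose sections are closed under the Lie bracket. All structures and mappings are of class $\mathcal C^\infty$. Let $\alpha$ be a nowhere zero real $1$-form annihilating $T^{1,0}M$. We call $M$ {\it pseudoconvex} if, for a suitable sign of $\alpha$, the Levi form $i\,d\alpha(L,\ov L)$ is non-negative on $T^{1,0}M$. Its kernel at $x$ is denoted by $\mathcal N_x$. We call $M$ {\it embeddable} near $p$ if a neighborhood of $p$ admits an embedding into $\cc^n$ whose components are annihilated by $T^{0,1}M$.

A {\it formal embedding} at $p$ always exists. This is an embedding $Z$ with $Z(p)=0$ such that $\ov LZ$ vanishes to infinite order at $p$ for all sections $\ov L$ of $T^{0,1}M$; see Appendix~\ref{appB}. Its Taylor series is unique up to a formal biholomorphism. The {\it type} of $M$ at $p$ is the D'Angelo type~\cite{DA82} of the hypersurface $Z(M)=\{r=0\}$ at the origin, that is, the supremum of $\operatorname{ord}(r\circ\gamma)/\operatorname{ord}\gamma$ over non-constant holomorphic germs $\gamma\colon(\cc,0)\to(\cc^n,0)$. We begin with the result for points of finite type.

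\begin{thm}\label{thm1}
Let $M$ be a pseudoconvex CR manifold of dimension $2n-1\geq7$. If $M$ has finite type at $p$, then $M$ is embeddable near $p$.
\end{thm}

Several cases of Theorem~\ref{thm1} are known. For a positive definite Levi form it is due to Kuranishi~\cite{Ku82} when $2n-1\geq9$, and to Akahori~\cite{Ak87} when $2n-1=7$. Catlin~\cite{Ca88,Ca94} proved the embeddability of pseudoconvex structures whose Levi form has at least three positive eigenvalues. Cho~\cite{Ch04} treated points of finite type at which the Levi form has at most one zero eigenvalue. As far as we know, the problem has been open for general points of finite type, in particular when the Levi form vanishes at $p$.

To state the general result, let $\la$ be a real function on $M$ and let $L$ be a section of $T^{1,0}M$ with $L(x)\in\mathcal N_x$. Then $[L,\ov L](x)$ lies in $T^{1,0}M\oplus T^{0,1}M$, and
\[
H\la(L):=L\ov L\la-[L,\ov L]^{0,1}\la
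\]
defines a Hermitian form on $\mathcal N_x$. Following Catlin~\cite{Ca84} (see also~\cite{St10}), we say that $M$ has {\it property $(P_q)$} near $p$ if there are a compact neighborhood $X$ of $p$ and a Hermitian metric on $T^{1,0}M$ with the following property. For each $A>0$ there is a smooth function $\la$ with $|\la|\leq1$ on $X$ such that the trace of $H\la$ on every $q$-dimensional subspace of $\mathcal N_x$, $x\in X$, is at least $A$. Property $(P_1)$ implies $(P_q)$ for all $q\geq1$. Our main theorem reads as follows.

\begin{thm}\label{thm2}
Let $M$ be a pseudoconvex CR manifold of dimension $2n-1\geq7$. If $M$ has property $(P_{n-3})$ near $p$, then $M$ is embeddable near $p$.
\end{thm}

The condition is vacuous when the Levi form has three positive eigenvalues. We will show that finite type implies $(P_1)$ on an abstract CR manifold. Thus Theorem~\ref{thm2} contains Theorem~\ref{thm1} and the cases listed above. It also applies at some points of infinite type, for instance when there are only countably many of them.

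Pseudoconvexity alone is not sufficient. The product of $\cc^{n-2}$ with Nirenberg's non-embeddable strongly pseudoconvex $3$-manifold~\cite{Ni74} is pseudoconvex, has property $(P_{n-1})$, and is not embeddable. Hence $q=n-2$ is the only value for which Theorem~\ref{thm2} leaves the sufficiency of $(P_q)$ undecided. Our method reaches neither this value nor dimension five; compare Nagel-Rosay~\cite{NR89}.

We now describe the origin of the method. Webster~\cite{We89} proved the strongly pseudoconvex case by a homotopy formula and a Nash-Moser iteration, and the regularity was improved by Ma-Michel~\cite{MM94} and Gong-Webster~\cite{GW12}. We start from the form of this scheme used by Gong~\cite{Go20} for Levi-flat structures. There the homotopy operator gains no derivative, and its bounds deteriorate as the domains shrink. The compatibility condition makes the new error superlinear, and smoothing compensates for the loss. One then needs rapid convergence in a single low norm only.

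An approximate embedding of a weakly pseudoconvex structure need not have a pseudoconvex image, so the scheme does not apply directly. As in Catlin~\cite{Ca94}, we keep $M$ fixed and construct an integrable almost complex structure on its pseudoconvex side. The main new point is to treat a cut-off at distance $\sigma$ from $M$ as a second smoothing operator. Since the integrability tensor vanishes to infinite order on $M$, the homotopy formula may lose any fixed power of $\sigma$. A formula with such a loss can be obtained from an $L^2$ inequality for compactly supported forms and interior elliptic estimates. No regularity theory at $M$ is required. Property $(P_{n-3})$ serves only to localize the problem.

In section~\ref{sec2} we set up the equations. In section~\ref{sec3} we construct the domains on which they are solved, and in section~\ref{sec4} we derive the homotopy formula. Section~\ref{sec5} contains one step of the iteration. Theorems~\ref{thm2} and~\ref{thm1} are proved in sections~\ref{sec6} and~\ref{sec7}, respectively. Two auxiliary facts are proved in the appendices.

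\section{Almost complex structures and an initial extension}\label{sec2}

We write $|\cdot|_{U;l}$ for the $\mathcal C^l$ norm on $U\subset\rr^{2n}$, and we omit $U$ when it is the whole domain. An almost complex structure is given by a {\it coframe}, that is, a column $\theta=(\theta^1,\dots,\theta^n)$ of complex $1$-forms with $\theta,\ov\theta$ pointwise independent. The $\theta^j$ span the $(1,0)$-forms. We have
\[
d=\mu+\pd+\db+\ov\mu,
\]
where $\mu$ and $\ov\mu$ are operators of order zero and of bidegrees $(2,-1)$ and $(-1,2)$. The structure is integrable if and only if
\[
\nu=\nu(\theta):=(d\theta)^{0,2}=\ov\mu\theta
\]
vanishes. We identify Hermitian forms with real $(1,1)$-forms, and set $H\var=i\pd\db\var$ for a real function $\var$. Thus $H\var(L)=L\ov L\var-[L,\ov L]^{0,1}\var$, in agreement with the introduction, and
\[
H(\chi\circ\var)=\chi'H\var+\chi''\,i\pd\var\wedge\db\var.
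\]
Since $(d\db\var)^{0,2}=-(d\pd\var)^{0,2}$, we also have
\begin{equation}\label{ddb}
d\db\var=\pd\db\var+\mu\db\var-\ov\mu\pd\var.
\end{equation}

Write $d\theta=\nu-\Gamma\wedge\theta$, where the matrix $\Gamma$ of $1$-forms is a smooth function of the $1$-jet of $\theta$. On $\cc^n$-valued $(0,q)$-forms define
\[
D=\db+\Gamma^{0,1}\wedge.
\]

\begin{lemma}\label{alg}
We have $D\nu=0$. If $a$ is a $\cc^n$-valued $(0,1)$-form, then pointwise
\begin{gather}
|D^2a|\leq C(|\nu|+|\nabla\nu|)(|a|+|\nabla a|),\label{DD}\\
|\nu(\theta-a)-(\nu-Da)|\leq C|a|(|\nu|+|a|+|\nabla a|),\quad\text{if } |a|\leq1/C.\label{newnu}
\end{gather}
Here $\nabla$ is the Euclidean gradient, and $C$ is uniform for $\theta$ in a $\mathcal C^1$ neighborhood of a given coframe.
\end{lemma}

\begin{proof}
Let $d_\Gamma=d+\Gamma\wedge$ and $R=d\Gamma+\Gamma\wedge\Gamma$. Then $d_\Gamma\theta=\nu$, and so $R\wedge\theta=d_\Gamma\nu$. The $(0,3)$ part of this identity is $D\nu=0$. Its $(1,2)$ part gives $|R^{0,2}|\leq C(|\nu|+|\nabla\nu|)$. The $(0,3)$ part of $d_\Gamma^2a=R\wedge a$ is
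\[
D^2a+\ov\mu(d_\Gamma a)^{1,1}=R^{0,2}\wedge a,
\]
which proves \eqref{DD}. Next, $d(\theta-a)=\nu-d_\Gamma a-\Gamma\wedge(\theta-a)$. Hence $\nu(\theta-a)$ is the $(0,2)$ part of $\nu-d_\Gamma a$ for the new structure. The new and old projections onto $(0,2)$-forms differ by $O(|a|)$, and \eqref{newnu} follows.
\end{proof}

Let $M$ be as in Theorem~\ref{thm2}. We identify a neighborhood of $p$ with a neighborhood of $0$ in $\rr^{2n-1}$, and let $y=(x,r)$ be the coordinates of $\rr^{2n-1}\times\rr$. The following formal extension is standard; see~\cite{Ca94}.

\begin{lemma}\label{init}
Near $0\in\rr^{2n}$ there is a coframe $\theta_0$ which induces the given CR structure and metric on $M=\{r=0\}$, such that $\nu(\theta_0)$ vanishes to infinite order on $M$ and $Hr\geq0$ on $T^{1,0}M$.
\end{lemma}

\begin{proof}
Let $\ov L_1,\dots,\ov L_{n-1}$ be an orthonormal frame of $T^{0,1}M$, and let $T$ be a real vector field on $M$ with $\alpha(T)\neq0$. By Borel's lemma, extend $\ov L_j$ to a field tangent to the level sets of $r$, with Taylor series $\exp(-ir\operatorname{ad}T)\ov L_j$ in $r$. Put $\ov L_n=\pd_r+iT$. Then $[\ov L_n,\ov L_j]=0$ to infinite order on $M$. A relation $[\ov L_j,\ov L_k]=\sum c_{jk}^l\ov L_l$ on $M$ persists to infinite order, with coefficients $\exp(-irT)c_{jk}^l$. Let $\theta_0$ be the $(1,0)$-coframe dual to $L_1,\dots,L_n$. On $T^{1,0}M$ the form $Hr$ is a non-zero multiple of the Levi form, and we fix its sign by the choice of $\pm T$.
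\end{proof}

We will correct $\theta_0$ on the side $r<0$ and then apply the following result.

\begin{thm}[Catlin~\cite{Ca88}]\label{catlin}
Consider a manifold with smooth boundary, of real dimension $2n$, carrying an integrable almost complex structure which is smooth up to the boundary. If the boundary is pseudoconvex near a boundary point $p$, then near $p$ there are $n$ holomorphic functions, smooth up to the boundary, with linearly independent differentials.
\end{thm}

\section{A family of thin lenses}\label{sec3}

For a coframe $\theta$ let $\om_0=i\sum\theta^j\wedge\ov{\theta^j}$. We denote by $\tr_V(H;\om)$ the trace of a Hermitian form $H$ on a complex subspace $V$ with respect to a metric $\om$. Let $\psi=|y|^2$.

\begin{lemma}\label{lens}
There are a ball $B$ centered at $0$, positive constants $C_1,\kappa,C,C_\beta$, and a smooth function $\la$ on $\ov B$, with $C_1\psi\leq1/2$ on $B$, such that the following hold for all small $\delta>0$. Set
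\[
g=4e^{r/\delta}+C_1\psi,\qquad\rho=g+\la,\qquad\Om_c=\{y\in B\colon r<0,\ \rho>c\}.
\]
\begin{enumerate}
\item[(i)] We have $\rho(0)>1$ and $\Om_0\subset\frac12B$. On $\Om_0$ we have $\rho<3$, $r>-2\delta$, and $|\pd_y^\beta g|+|\pd_y^\beta\rho|\leq C_\beta\delta^{-|\beta|}$.
\item[(ii)] For the structure $\theta_0$ we have $H(-\log(-r)+C_1\psi)\geq\om_0$ on $B\cap\{r<0\}$.
\item[(iii)] For any structure $\theta$ with $|\theta-\theta_0|_1\leq\delta^9$ we have $Hg\geq0$ on $\Om_0$. Moreover, with $\om_1=\om_0+\kappa Hg$, we have on $\Om_0$
\[
|H\rho|_{\om_1}\leq C,\qquad\tr_V(H\rho;\om_1)\geq1/2\quad\text{if }\dim V\geq n-3.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first take $\theta=\theta_0$. For a unit vector $L=\sum v_jL_j$ at $(x,r)$, let $\mathcal L(L)\geq0$ be the value of $Hr$ at $(x,0)$ on $\sum_{j<n}v_jL_j$. Since $Lr=v_n$, we have
\begin{equation}\label{oka}
Hr(L)\geq\mathcal L(L)-C|r|-C|Lr|.
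\end{equation}
For $r<0$ this gives, with $C'$ independent of $\delta$,
\begin{gather*}
H(-\log(-r))(L)=\frac{Hr(L)}{|r|}+\frac{|Lr|^2}{r^2}\geq-C',\\
H(e^{r/\delta})(L)\geq e^{r/\delta}\Bigl(\frac{\mathcal L(L)}{\delta}+\frac{|Lr|^2}{2\delta^2}\Bigr)-C'.
\end{gather*}
The form $H\psi$ is positive definite near $0$. Thus we can choose $C_1$ so that (ii) holds and
\begin{equation}\label{Hg}
Hg(L)\geq1+4e^{r/\delta}\Bigl(\frac{\mathcal L(L)}{\delta}+\frac{|Lr|^2}{2\delta^2}\Bigr).
\end{equation}
Choose $B$ so small that $C_1\psi\leq1/2$ on $B$ and $M\cap\ov B\subset X$. Choose $C_2$ with $C_2\psi\geq3$ outside $\frac12B$. By property $(P_{n-3})$ there is a function $\la_0(x)$ with $|\la_0|\leq1/4$ such that
\[
\la:=\la_0-2-C_2\psi
\]
satisfies $\tr_V(H\la;\om_0)\geq2$ for all $(n-3)$-dimensional $V\subset\mathcal N_x$, $x\in M\cap\ov B$. Now (i) is immediate, and $4e^{r/\delta}>1$ on $\Om_0$.

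Let $\Lambda$ bound $|H\la(L)|$ for unit vectors $L$, and put $\kappa=1/(4n\Lambda+4)$. Let $V$ have dimension $n-3$ at a point of $\Om_0$. Take an $\om_0$-orthonormal basis of $V$ which diagonalizes $Hg$. Let $g_j$ and $\la_j$ be the diagonal entries of $Hg$ and $H\la$, and let $G=\sum g_j$. Then
\begin{equation}\label{trace}
\tr_V(H\rho;\om_1)=\sum\la_j+\sum\frac{g_j(1-\kappa\la_j)}{1+\kappa g_j}
\geq\sum\la_j+\frac{G}{2(1+\kappa G)}.
\end{equation}
If $G\geq1/\kappa$, the right side is at least $-n\Lambda+1/(4\kappa)=1$.

If $G\leq1/\kappa$, we claim that $\sum\la_j\geq1$ when $\delta$ is small. Otherwise, there are sequences $\delta\to0$ and $V\to V_\infty$ for which the claim fails. The base point $x$ of $V_\infty$ is in $M\cap\ov B$. By \eqref{Hg}, $\mathcal L(L)$ and $Lr$ vanish for $L\in V_\infty$. As the Levi form is semidefinite, $V_\infty\subset\mathcal N_x$. This contradicts the choice of $\la$.

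Hence the trace in \eqref{trace} is at least $1$. By averaging over subsets of an orthonormal basis, the same is true when $\dim V>n-3$; here we use $n\geq4$. The eigenvalues of $H\rho$ with respect to $\om_1$ are bounded by $\Lambda+1/\kappa$. Finally, if $|\theta-\theta_0|_1\leq\delta^9$, the matrices of $Hg$ and $H\rho$ in the respective coframes change by $O(\delta^7)$. This proves (iii).
\end{proof}

\section{A homotopy formula with weights}\label{sec4}

Let $K_l$ be the constants in the smoothing estimate \eqref{smooth} below; they depend only on $n$ and $l$. Let $b\geq11$ be an integer depending only on $n$, to be fixed in the proof of Lemma~\ref{reg}. We consider parameters
\[
0<\sigma\leq\delta,\qquad\tau=\sigma^b,\qquad0\leq c\leq1.
\]
We say that a coframe $\theta$ on $\ov B$ is {\it $(\sigma,c)$-admissible} if
\begin{gather}
\theta=\theta_0\quad\text{on }\{r\geq-5\sigma\},\label{ad1}\\
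|\theta-\theta_0|_{3+l}\leq K_{3+l}\,\delta^{10}\tau^{-l},\quad l=0,1,\dots,\label{ad2}\\
\e:=|\nu(\theta)|_{\Om_c;1}\leq\tau.\label{ad3}
\end{gather}
In this section and the next, $\theta$ is admissible and $\delta$ is sufficiently small. All constants, including the upper bound for $\delta$, are independent of $\delta,\sigma,c$ and $\theta$. We write $X\preceq Y$ if $X\leq C\tau^{-m}Y$ with $m$ depending only on $n$. We write $X=O(\tau^\infty)$ if $|X|\leq C_R\tau^R$ for every $R$. By Lemma~\ref{init} and \eqref{ad1},
\begin{equation}\label{flat}
|\nu|+|\nabla\nu|=O(\tau^\infty)\quad\text{on }\{-5\sigma\leq r\leq0\}.
\end{equation}

On $\Om_c$ define
\[
t=\rho-c,\qquad s=\log\sigma-\log(-r)+C_1\psi.
\]
Note that $0<t<3$. Also, $s\geq-1$ implies $r>-5\sigma$, and $s\leq3$ implies $r<-\sigma/21$. Fix a smooth convex function $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi>0$ on $(0,\infty)$, and $\chi'\leq1$. We work on the open set
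\[
W=\{y\in\Om_c\colon t>\sigma,\ s<5\},
\]
which is relatively compact in $\Om_c$. For a constant $k\geq4$, define a metric and two weights by
\[
\om=\om_1+\frac8t\,i\pd t\wedge\db t,\qquad
\var=-\frac kt+\sigma^{-8}\chi(s),\qquad
h=t^{-1/2}+\sigma^{-1}\chi(s).
\]
Stretching a metric to suppress a negative eigenvalue goes back to Andreotti-Vesentini~\cite{AV65}. On $W$ we have
\begin{equation}\label{comp}
\om_0\leq\om\leq C\sigma^{-3}\om_0,\qquad|dt|_\om^2\leq Ct,\qquad|ds|_\om\leq C\sigma^{-1}.
\end{equation}
For $\cc^n$-valued forms put
\[
\|u\|^2=\int_W|u|_\om^2\,e^\var\,\frac{\om^n}{n!},\qquad Q(u)=\|Du\|^2+\|D^*u\|^2,
\]
where $D^*$ is the formal adjoint for this norm. The unweighted Euclidean norms are denoted by $\|\cdot\|_{L^2}$ and $\|\cdot\|_{H^2}$.

\begin{lemma}\label{basic}
There is a constant $k$ such that all $(0,2)$-forms $u\in H_0^1(W)$ satisfy
\begin{equation}\label{bas}
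4\|u\|^2+4\|\,|dh|_\om u\|^2\leq Q(u).
\end{equation}
\end{lemma}

\begin{proof}
We first bound the sum $\Theta$ of the $n-2$ smallest eigenvalues of $H\var$ with respect to $\om$. Let $\dim V=n-2$. Choose $V'\subset V\cap\ker\pd t$ of dimension $n-3$, and an $\om$-unit vector $L\in V$ which is $\om$-orthogonal to $V'$. The metrics $\om$ and $\om_1$ agree on $V'$, and $L$ is also $\om_1$-orthogonal to $V'$. With $\ell=|L|_{\om_1}^2\in(0,1]$, Lemma~\ref{lens} gives
\[
\tr_V(Ht;\om)=(1-\ell)\tr_{V'}(H\rho;\om_1)+\ell\tr_V(H\rho;\om_1)\geq1/2.
\]
Since $|Lt|^2\leq t/8$, we obtain
\[
\tr_V(H(-1/t);\om)=t^{-2}\tr_V(Ht;\om)-2t^{-3}|Lt|^2\geq t^{-2}/4.
\]
On $\{s>-1\}$ we have $\theta=\theta_0$, and so $Hs\geq\om_0$ there. By \eqref{comp},
\begin{equation}\label{Theta}
\Theta\geq\frac{k}{4t^2}+\frac{\chi'(s)}{C\sigma^5}.
\end{equation}

Next we bound the torsion. We have $|d\om_0|_\om+|\Gamma|_\om\leq C$, and $|\mu|_\om\leq C\sigma^{-2}\e\leq C$. Applying $d$ to \eqref{ddb}, we get $|dHg|_\om\leq C\e\delta^{-2}\leq C$. Moreover,
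\[
d(t^{-1}\pd t\wedge\db t)=d(t^{-1}dt\wedge\db t)=-t^{-1}dt\wedge d\db t,
\]
and $|d\db t|_\om\leq C$ by \eqref{ddb} and Lemma~\ref{lens}~(iii). Therefore $|d\om|_\om^2\leq C/t$.

We apply Lemma~\ref{BK} to the components of $u$ and obtain
\[
\int_W(\Theta-Ct^{-2})|u|_\om^2\,e^\var\,\frac{\om^n}{n!}\leq4Q(u),
\]
where $C$ does not depend on $k$. By \eqref{comp} we also have $1+|dh|_\om^2\leq Ct^{-2}+C\sigma^{-4}\chi'(s)$. In view of \eqref{Theta}, we get \eqref{bas} for large $k$ and small $\delta$.
\end{proof}

From now on $k$ is fixed. Fix also a smooth function $\zeta\colon\rr\to[0,1]$ with $\zeta=1$ on $(-\infty,0]$ and $\zeta=0$ on $[1,\infty)$. The function
\[
\eta=\zeta(s-3)\,\zeta(3-t/\sigma)
\]
equals $1$ on $\{s\leq3,\ t\geq3\sigma\}$. Its support has distance at least $\sigma^2/C$ from $\pd W$.

By \eqref{bas} and G\aa rding's inequality, $Q^{1/2}$ is an equivalent norm on $H_0^1(W)$. Thus, for a smooth $(0,2)$-form $f$ on $\ov W$, there is a unique $u\in H_0^1(W)$ with $(DD^*+D^*D)u=f$. It is smooth in $W$. This gives the homotopy formula
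\begin{equation}\label{hom}
f=Da+E,\qquad a:=D^*u,\quad E:=D^*Du.
\end{equation}
Although $D^2\neq0$, the remainder $E$ is controlled by $Df$ and $D^2a$. The effect of $\pd W$ is removed by a decay estimate in the manner of Agmon~\cite{Ag82}.

\begin{prop}\label{homest}
Each of $\|e^hu\|$, $\|e^hDu\|$ and $\|e^ha\|$ is at most $\|e^hf\|$. Furthermore,
\begin{equation}\label{Eest}
\|\eta E\|^2\leq2\|\eta^2(Df-D^2a)\|\,\|e^hf\|+O(\tau^\infty)\|e^hf\|^2.
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal D=(D,D^*)$ and $v=e^hu$. Then $\mathcal Dv=e^h\mathcal Du+Sv$, where $S$ has order zero and $|Sv|_\om\leq|dh|_\om|v|_\om$. Testing the equation with $e^{2h}u$ gives
\[
Q(v)-\|Sv\|^2=\RE(e^hf,v).
\]
By \eqref{bas}, both $\|v\|$ and $\|Sv\|$ are at most $\frac12Q(v)^{1/2}$. Hence $Q(v)^{1/2}\leq\frac23\|e^hf\|$, and the first assertion follows.

Since $\eta^2E$ has compact support,
\[
\|\eta E\|^2=(D(\eta^2E),Du)\leq\|\eta^2DE\|\,\|Du\|+2\|\eta E\|\,\|\,|d\eta|_\om Du\|.
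\]
By \eqref{hom}, $DE=Df-D^2a$. On $\supp d\eta$ we have $t\leq3\sigma$ or $s\geq3$. Thus $h\geq(3\sigma)^{-1/2}$ there, and $|d\eta|_\om e^{-h}=O(\tau^\infty)$. This proves \eqref{Eest}.
\end{proof}

We apply the formula to
\[
f=\zeta(s+1)\,\nu.
\]
On $\supp f$ we have $s\leq0$, and so $2h+\var\leq0$. Therefore
\begin{equation}\label{ehf}
\|e^hf\|\preceq\e.
\end{equation}

\begin{lemma}\label{reg}
For a suitable $b=b(n)$, the form $w=e^{\var/2}u$ satisfies
\[
\|w\|_{H^2(\supp\eta)}\preceq\e,\qquad|w|_{\supp\eta;R}\leq C_R\tau^{-9R/8-m}\quad(R\geq0),
\]
where $m$ depends only on $n$.
\end{lemma}

\begin{proof}
We have $Pw=e^{\var/2}f$ for $P=e^{\var/2}(DD^*+D^*D)e^{-\var/2}$. In the frame $\ov{\theta^i}\wedge\ov{\theta^j}$, the principal part of $P$ is scalar, and it is a constant multiple of that of the Laplacian of $\om$. The coefficients of $P$ are polynomials in the following quantities: smooth functions of the $3$-jet of $\theta$; derivatives of $g,t,\var$ of order at most $4$; the function $1/t$; and the function $\om_0^n/\om^n$. By Lemma~\ref{lens}~(i) and \eqref{ad2}, there is an integer $m_0\geq2$, depending only on $n$ and not on $b$, such that on $W$
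\begin{equation}\label{coef}
|\pd_y^\beta F|\leq C_\beta\sigma^{-m_0(1+|\beta|)}\tau^{-|\beta|},\qquad
|\pd_y^\beta e^{\pm\var/2}|\leq C_\beta\sigma^{-m_0|\beta|}e^{\pm\var/2}.
\end{equation}
Here $F$ is any coefficient of $P$, of $D^*$, or of $e^{\var/2}f$. For the last one we use $\var\leq0$ on $\supp f$.

Let $y_0\in\supp\eta$. By \eqref{comp} there is a linear map $\Lambda$ which pulls the metric at $y_0$ back to the Euclidean metric, with $|\Lambda|\leq C$ and $|\Lambda^{-1}|\leq C\sigma^{-3/2}$. Substitute
\[
y=y_0+\ell\Lambda y',\qquad\ell=\tau\sigma^{2m_0+4}.
\]
The ball $|y'|<1$ is mapped into $W$. By \eqref{coef}, the operator $\ell^2P$ is uniformly elliptic on this ball. Its coefficients and those of $\ell^2e^{\var/2}f$ are bounded in every $\mathcal C^R$ norm. Hence the interior $H^2$ and $\mathcal C^R$ estimates hold in $y'$ with uniform constants.

Take $b=8(2m_0+6)$. When we return to $y$, each derivative costs at most $C\sigma^{-2}\ell^{-1}=C\tau^{-9/8}$. The Jacobian of the substitution, and the number of images of $\{|y'|<1/2\}$ needed to cover $\supp\eta$, contribute fixed powers of $\tau$. Finally, $\|w\|_{L^2(W)}+\|Pw\|_{L^2(W)}\preceq\e$ by Proposition~\ref{homest} and \eqref{ehf}. Both estimates follow.
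\end{proof}

\section{Approximate solutions via the homotopy formula}\label{sec5}

Take a Schwartz function $\phi$ on $\rr^{2n}$ whose Fourier transform equals $1$ near $0$. For $0<\tau<1$, let $S_\tau$ be the convolution with
\[
\tau^{-2n}\phi(y/\tau)\,\zeta(2|y|/\sqrt\tau-1).
\]
It enlarges supports by at most $\sqrt\tau$. The last factor changes the kernel by $O(\tau^\infty)$ in $L^1$. Hence, for compactly supported $v$ and $R\geq2$,
\begin{equation}\label{smooth}
|S_\tau v|_l\leq K_l\tau^{-l-n}\|v\|_{L^2},\qquad|v-S_\tau v|_1\leq C_R\tau^{R-1}|v|_R.
\end{equation}
We apply $S_\tau$ to the Euclidean coefficients of a form. We also need the interpolation inequality on a ball $U$ of radius $\ell\leq1$,
\begin{equation}\label{interp}
|v|_{U;1}\leq C_R\bigl(\ell^{-n-1}\|v\|_{L^2(U)}+\ell^{R-1}|v|_{U;R}\bigr),\quad R\geq2.
\end{equation}

\begin{prop}\label{step}
There is an integer $m=m(n)$ with the following property. Let $\theta$ be $(\sigma,c)$-admissible with $\e\leq\tau^{m+5}$. Put
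\[
\tau_+=\tau^{5/4},\qquad\vartheta=k/\log(1/\tau).
\]
Then there is a smooth $\cc^n$-valued $1$-form $a_+$, compactly supported in $B\cap\{r<-\sigma/30\}$, such that
\begin{gather}
|a_+|_l\leq K_l\,\tau_+^{-l}\,\tau^{-m}\e,\quad l\geq0,\label{aplus}\\
|\nu(\theta-a_+)|_{\Om_{c+3\vartheta};1}\leq\tau^{-m}\e^{3/2}+O(\tau^\infty).\label{eplus}
\end{gather}
\end{prop}

\begin{proof}
Let $a$ and $E$ be given by \eqref{hom} for $f=\zeta(s+1)\nu$. Define
\[
\eta_1=\zeta(s-2)\,\zeta(2-t/\vartheta),\qquad a_1=\eta_1a,\qquad a_+=S_{\tau_+}a_1.
\]
On $\supp\eta_1$ we have $s\leq3$ and $t\geq\vartheta\geq3\sigma$. Thus $a_+$ has the required support, and
\begin{equation}\label{wt}
\eta=1,\qquad e^{-\var}\leq\tau^{-1}\exp(-\sigma^{-8}\chi(s))\qquad\text{on }\supp\eta_1.
\end{equation}
By Proposition~\ref{homest} and \eqref{ehf}, we get $\|a_1\|_{L^2}\preceq\e$. Then \eqref{smooth} gives \eqref{aplus} for all large $m$, a constant being absorbed by one power of $\tau$. Since $\e\leq\tau^{m+5}$, it follows that
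\begin{equation}\label{a3l}
|a_+|_{3+l}\leq K_{3+l}\,\tau\,\tau_+^{-l}.
\end{equation}

Next, $a_1=\eta_1D^*(e^{-\var/2}w)$. By Lemma~\ref{reg}, \eqref{coef} and \eqref{wt}, we have $|a_1|_R\leq C_R\tau^{-9R/8-m'}$ with $m'=m'(n)$. As $9/8<5/4$, the second inequality in \eqref{smooth} yields
\[
|a_+-a_1|_1=O(\tau^\infty),\qquad|a_1|_1\preceq\e+O(\tau^\infty).
\]
Let $\nu_+=\nu(\theta-a_+)$. The form $\nu(\theta)$ is a smooth function of the $1$-jet of $\theta$, and $a_1$ has type $(0,1)$. Hence \eqref{newnu} gives
\begin{equation}\label{lin}
|\nu_+-(\nu-Da_1)|\preceq\e^2+O(\tau^\infty)\quad\text{on }\Om_c.
\end{equation}

On $\Om_{c+2\vartheta}$ we have $\eta_1f=f$. By the homotopy formula,
\[
\nu-Da_1=I_1+I_2+I_3,\qquad I_1=\nu-f,\quad I_2=-\db\eta_1\wedge a,\quad I_3=\eta_1E.
\]
We estimate the three terms in $L^2(\Om_{c+2\vartheta})$. The term $I_1$ is supported in $\{s\geq-1\}$, and it is $O(\tau^\infty)$ by \eqref{flat}. The term $I_2$ is supported in $\{2\leq s\leq3\}$, and it is $O(\tau^\infty)$ by \eqref{wt} and $\|a\|\preceq\e$.

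For $I_3$ we use the compatibility condition $D\nu=0$. It gives $Df=\db(\zeta(s+1))\wedge\nu$. This form is supported in $\{-1\leq s\leq0\}$, where $\var\leq0$. Thus $\|Df\|=O(\tau^\infty)$. By \eqref{DD}, \eqref{coef} and Lemma~\ref{reg},
\[
\|\eta^2D^2a\|\preceq\e\,\|w\|_{H^2(\supp\eta)}\preceq\e^2.
\]
Now \eqref{Eest} and \eqref{wt} show that $\|I_3\|_{L^2}\preceq\e^{3/2}+O(\tau^\infty)$. Together with \eqref{lin}, this proves
\begin{equation}\label{L2new}
\|\nu_+\|_{L^2(\Om_{c+2\vartheta})}\preceq\e^{3/2}+O(\tau^\infty).
\end{equation}

It remains to pass to the $\mathcal C^1$ norm at a point $y\in\Om_{c+3\vartheta}$. If $r(y)\geq-\sigma/30$, then $\nu_+=\nu$ near $y$, and \eqref{flat} applies. Otherwise the ball of radius $\tau^2$ about $y$ lies in $\Om_{c+2\vartheta}$. By \eqref{ad2} and \eqref{a3l}, $|\nu_+|_R\leq C_R\tau^{-5R/4}$. We apply \eqref{interp} with $\ell=\tau^2$ and use \eqref{L2new}. This gives \eqref{eplus} for large $m$.
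\end{proof}

\section{The proof for CR manifolds with property $(P_{n-3})$}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $m$ be as in Proposition~\ref{step}, and let $A=4m+10$. Define
\[
\sigma_0=\delta,\quad\sigma_{j+1}=\sigma_j^{5/4},\quad\tau_j=\sigma_j^b,\qquad
c_0=0,\quad c_{j+1}=c_j+\frac{3k}{\log(1/\tau_j)}.
\]
When $\delta$ is small, we have for all $j$
\begin{equation}\label{small}
c_j\leq\frac{15k}{\log(1/\tau_0)}\leq1,\qquad5\sigma_{j+1}\leq\frac{\sigma_j}{30},\qquad\sum_i\tau_i\leq\delta^{10}.
\end{equation}
Starting with $\theta_0$, we construct $(\sigma_j,c_j)$-admissible coframes $\theta_j$ such that
\begin{equation}\label{ind}
\e_j:=|\nu(\theta_j)|_{\Om_{c_j};1}\leq\tau_j^A.
\end{equation}

The lens $\Om_0$ lies in $\{-2\delta<r<0\}$, and $\nu(\theta_0)$ vanishes to infinite order on $r=0$. Hence $\e_0\leq\delta^{bA}$ for small $\delta$. This is \eqref{ind} for $j=0$.

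Suppose that $\theta_0,\dots,\theta_j$ have been constructed. Let $a_{+,j}$ be the form given by Proposition~\ref{step} for $\theta_j$, and set $\theta_{j+1}=\theta_j-a_{+,j}$. Condition \eqref{ad1} for $\theta_{j+1}$ follows from \eqref{small}. By \eqref{a3l},
\[
|\theta_{j+1}-\theta_0|_{3+l}\leq K_{3+l}\sum_{i\leq j}\tau_i\tau_{i+1}^{-l}\leq K_{3+l}\,\delta^{10}\tau_{j+1}^{-l},
\]
which is \eqref{ad2}. By \eqref{eplus}, for every $R$,
\begin{equation}\label{rec}
\e_{j+1}\leq\tau_j^{-m}\e_j^{3/2}+C_R\tau_j^R.
\end{equation}
We take $R=2A$ and note that $3A/2-m\geq5A/4+2$. Then $\e_{j+1}\leq\tau_j^{5A/4}=\tau_{j+1}^A$, provided $\delta$ is less than a constant independent of $j$. This completes the induction, and we now fix $\delta$.

The convergence of all derivatives requires no further smallness. Suppose that $\e_j=O(\tau_j^{A'})$ as $j\to\infty$, for some $A'\geq A$. Since $\frac45(\frac32A'-m)\geq A'+2$, inequality \eqref{rec} with $R\geq2A'$ gives $\e_j=O(\tau_j^{A'+2})$. Therefore $\e_j=O(\tau_j^R)$ for all $R$. By \eqref{aplus}, $\theta_j$ converges in $\mathcal C^\infty(\ov B)$ to a coframe $\theta_\infty$.

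We have $\theta_\infty=\theta_0$ for $r\geq0$, and $\nu(\theta_\infty)=0$ on $\Om_1$. Since $\rho(0)>1$, the set $\Om_1$ contains all points near $0$ with $r<0$. Thus, near $0$, $\theta_\infty$ is an integrable structure on $\{r\leq0\}$. Its boundary is pseudoconvex and carries the given CR structure. The functions provided by Theorem~\ref{catlin} restrict to the desired embedding of $M$.
\end{proof}

\section{The proof for CR manifolds of finite type}\label{sec7}

For boundaries of domains in $\cc^n$, Catlin~\cite{Ca84} proved that finite type implies property $(P_1)$. We cannot quote this result, since the image of a formal embedding need not be pseudoconvex. We give a direct argument. Its first step is related to the Levi core of Dall'Ara-Mongodi~\cite{DM23} and Treuer~\cite{Tr24}. The remaining steps are a formal version of results of Diederich-Forn\ae ss~\cite{DF78} and Bedford-Forn\ae ss~\cite{BF81}.

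\begin{prop}\label{ftP}
Let $M$ be a pseudoconvex CR manifold. If the condition defining $(P_1)$ fails on a compact set $X\subset M$, then $X$ contains uncountably many points of infinite type.
\end{prop}

\begin{proof}
{\it Step 1. A null vector field tangent to a closed set.} Let $\Sigma$ be the compact set of unit vectors in $\mathcal N_x$, $x\in X$. By assumption there is $A>0$ such that the convex set $\{H\la|_\Sigma\colon\sup_X|\la|\leq1\}$ contains no function which is everywhere greater than $A$. By the Hahn-Banach theorem, there is a probability measure $\varpi$ on $\Sigma$ such that
\[
\int H\la\,d\varpi\leq A\sup_X|\la|\quad\text{for all }\la.
\]
Let $K\subset X$ be the projection of $\supp\varpi$, and let $I_K$ be the ideal of real smooth functions vanishing on $K$. For $f\in I_K$ take $\la=\e^2(1-\cos(f/\e))$. Over $K$ we have $H\la(L)=|Lf|^2$. Letting $\e\to0$, we see that $Lf=0$ for all $L\in\supp\varpi$. Hence, for every $x\in K$,
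\[
\mathcal E_x:=\{L\in\mathcal N_x\colon Lf=0\text{ for all }f\in I_K\}\neq0.
\]
This space is the common kernel of a family of smooth linear forms on $T^{1,0}M$. Near a point of $K$ at which its dimension is minimal, it is the restriction to $K$ of a smooth subbundle. We replace $M$ by a small neighborhood of that point, and choose a nowhere zero section $L$ of the subbundle.

Let $\mathfrak g$ be the real Lie algebra generated by $\RE L$ and $\IM L$. It preserves $I_K$. If $Y_0$ is one of the two generators, then $\alpha(Y_0)=0$, and $d\alpha(Y_0,\cdot)$ is a multiple of $\alpha$ at each point of $K$. From
\[
\alpha([Y_0,Y])=Y_0(\alpha(Y))-d\alpha(Y_0,Y)
\]
we conclude by induction that
\begin{equation}\label{aY}
\alpha(Y)\in I_K,\quad Y\in\mathfrak g.
\end{equation}
Fix a real field $T$ with $\alpha(T)=1$. For a real field $Y$ write $Y=\pi Y+\ov{\pi Y}+\alpha(Y)T$ with $\pi Y\in T^{1,0}M$. Let $N'$ be the maximum over $x\in K$ of the dimension of the complex span of $\{\pi Y(x)\colon Y\in\mathfrak g\}$. It is attained on a non-empty relatively open subset of $K$. This subset has no isolated point, because $\mathcal E_x\neq0$, and so it is uncountable. We will show that each of its points $p$ has infinite type.

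\medskip
{\it Step 2. The formal orbit.} We use a formal version of Nagano's theorem~\cite{Na66}. Choose $Y_1,\dots,Y_N\in\mathfrak g$ whose values form a basis of $\mathfrak g(p)$. Define an immersion by
\[
\Phi(\xi)=\exp(\xi_NY_N)\circ\cdots\circ\exp(\xi_1Y_1)(p),\quad\xi\in\rr^N.
\]
Let $I$ be the ideal of germs $f$ such that $f\circ\Phi$ is flat at $0$. This means that $Y_1^{\beta_1}\cdots Y_N^{\beta_N}f(p)=0$ for all $\beta$. By commuting factors, any product of elements of $\mathfrak g$ is a linear combination of these ordered monomials and of products whose leftmost factor vanishes at $p$. Thus $f\in I$ if and only if $f$ and all its iterated derivatives along $\mathfrak g$ vanish at $p$.

Consequently $I_K\subset I$, and $\mathfrak g$ preserves $I$. The latter shows that the $Y_j$ are tangent to the image of $\Phi$ to infinite order at $p$. Therefore the $\pd\Phi/\pd\xi_j$ are linear combinations of the $Y_l\circ\Phi$, up to flat terms. By \eqref{aY}, $\Phi^*\alpha$ is flat at $0$.

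Let $Z$ be a formal embedding at $p$, and let $r$ now denote a defining function of $Z(M)$ in $\cc^n$. Let $F\in\cc[[\xi]]^n$ be the Taylor series of $Z\circ\Phi$. Up to flat terms, $Z^*\pd r$ is a multiple of $\alpha$. Hence, as formal series,
\begin{equation}\label{tang}
r\circ F=0,\qquad F^*\pd r=0.
\end{equation}
For $Y\in\mathfrak g$ we have $YZ=(\pi Y)Z$ modulo $I$. By the choice of $p$, the Jacobian matrix of $F$ has complex rank $N'$ at $0$, and all its minors of order $N'+1$ are zero. By the formal rank theorem, $F=G\circ F'$. Here $F'$ consists of $N'$ components of $F$ with independent differentials, and $G$ is a formal holomorphic immersion. Thus $F'$ parametrizes a formal generic submanifold of $\cc^{N'}$ of CR dimension $N-N'$. We have $N>N'$, since $\pi\RE L$ and $\pi\IM L$ are both multiples of $L$. After a complex linear change in $\cc^{N'}$ and a formal real change of $\xi$, we have
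\[
F'=(z,\,u+i\Psi(z,\ov z,u)),\qquad\xi=(z,u)\in\cc^{N-N'}\times\rr^{2N'-N},
\]
where $\Psi$ is a real formal series of order at least $2$.

\medskip
{\it Step 3. A formal disc.} Let $\mathcal T$ be the harmonic conjugation on the circle $|w|=1$, normalized by $\mathcal Tv(1)=0$. With a real formal parameter $\e$, we solve Bishop's equation~\cite{Bi65}
\[
z=(\e(w-1),0,\dots,0),\qquad u=-\mathcal T\Psi(z,\ov z,u).
\]
Since $\Psi$ has order at least $2$, the coefficients of $u=\sum_{j\geq2}\e^ju_j$ are determined recursively, and they are trigonometric polynomials. The coefficients of $u+i\Psi$ extend to holomorphic polynomials in $w$ which vanish at $w=1$. Composing with $G$, we obtain
\[
\gamma(\e,w)=\sum_{j\geq1}\e^j\gamma_j(w),\qquad\gamma_j(1)=0,\quad\gamma_1'(1)\neq0,
\]
where the $\gamma_j$ are holomorphic polynomials. Write $r\circ\gamma=\sum\e^jf_j(w,\ov w)$. By \eqref{tang}, each real polynomial $f_j$ vanishes on $|w|=1$ together with $\pd_wf_j$, and hence together with its gradient.

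The CR structure induced by $Z$ agrees with the given one to infinite order at $p$. So, for a suitable sign of $r$, we have as in \eqref{oka}
\[
Hr(v)\geq-C\bigl(|r|\,|v|^2+|v|\,|\pd r(v)|\bigr)-C_l|y|^l|v|^2
\]
for $y\in\cc^n$ near $0$, $v\in\cc^n$, and every $l$. Suppose that $f_j$ is the first non-zero coefficient. Truncate $\gamma$ at an order $l>j$, and let $f$ be the composition of $r$ with the truncation. For small $\e>0$ and $|w|\leq1$ we get
\[
\Delta f\geq-C\e(|f|+|\nabla f|)-C\e^l.
\]
Dividing by $\e^j$ and letting $\e\to0$, we find $\Delta f_j\geq0$ on the disc. By Green's formula, the integral of $\Delta f_j$ over the disc is zero. Thus $f_j$ is harmonic with zero boundary values, a contradiction. We have proved that $r\circ\gamma=0$.

Fix $l$. For a curve $\sum_{j\geq1}v_jw^j$, consider the conditions that $v_1\neq0$ and that $r$ vanish on the curve to order greater than $l$. They form a finite system of real polynomial equations, and one inequality, in the real and imaginary parts of $v_1,\dots,v_l$. The curve $\gamma(\e,1+w)$ solves this system over the ordered field $\rr((\e))$. By the Tarski-Seidenberg transfer principle, the system has a solution over $\rr$. Since $l$ is arbitrary, $p$ has infinite type.
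\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Lemma~\ref{open}, all points in a compact neighborhood of $p$ have finite type. By Proposition~\ref{ftP}, $M$ has property $(P_1)$ near $p$. Hence it has property $(P_{n-3})$, and Theorem~\ref{thm2} applies.
\end{proof}

\appendix

\section{An $L^2$ inequality for almost complex structures}\label{appA}

For an integrable structure the next lemma is a case of the Bochner-Kodaira-Nakano inequality with torsion~\cite{De86}. We verify it without integrability, using the method of Siu~\cite{Si82}.

\begin{lemma}\label{BK}
Let $\om$ be a Hermitian metric on an almost complex manifold of real dimension $2n\geq6$. Let $\var$ be a real function, and let $\Theta$ be the sum of the $n-2$ smallest eigenvalues of $H\var$. Write $\om_{[j]}=\om^j/j!$, and take norms and adjoints with respect to $e^\var\om_{[n]}$. Then every compactly supported $(0,2)$-form $u$ satisfies
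\[
\int\bigl(\Theta-C_n|d\om|^2-C_n|\mu|^2\bigr)|u|^2e^\var\om_{[n]}\leq2\|\db u\|^2+2\|\db^*u\|^2.
\]
\end{lemma}

\begin{proof}
Let $v=\db u$ and $\beta=\pd u+\pd\var\wedge u$. We have the pointwise algebraic identities
\begin{gather*}
\ov u\wedge u\wedge\om_{[n-2]}=|u|^2\om_{[n]},\qquad i\,\ov v\wedge v\wedge\om_{[n-3]}=|v|^2\om_{[n]},\\
i\,\ov\beta\wedge\beta\wedge\om_{[n-3]}=\bigl(|\beta\wedge\om_{[n-2]}|^2-|\beta|^2\bigr)\om_{[n]}.
\end{gather*}
In a unitary coframe in which $H\var$ is diagonal with entries $\var_j$, we also have
\[
H\var\wedge\ov u\wedge u\wedge\om_{[n-3]}=\sum_{|J|=2}\sum_{j\notin J}\var_j|u_J|^2\om_{[n]}\geq\Theta|u|^2\om_{[n]}.
\]
From $\pd\db+\db\pd=-(\mu\ov\mu+\ov\mu\mu)$ we get
\[
\db\beta+\pd v+\pd\var\wedge v=-\pd\db\var\wedge u+O(|\mu|^2|u|).
\]
Apply Stokes' theorem to $ie^\var\ov u\wedge(\beta+v)\wedge\om_{[n-3]}$. For reasons of bidegree, $d$ acts as $\db$ on the term with $\beta$, and as $\pd$ on the term with $v$. We obtain
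\begin{align*}
\|\beta\|^2+\int\Theta|u|^2e^\var\om_{[n]}&\leq\|v\|^2+\|\beta\wedge\om_{[n-2]}\|^2\\
&\quad+C\int\bigl(|d\om|\,|u|(|\beta|+|v|)+|\mu|^2|u|^2\bigr)e^\var\om_{[n]},
\end{align*}
with $C$ depending only on $n$. The first algebraic identity and Stokes' theorem give $|\db^*u|=|\beta\wedge\om_{[n-2]}+u\wedge\pd\om_{[n-2]}|$. The lemma now follows from the Cauchy-Schwarz inequality.
\end{proof}

\section{Formal embeddings and openness of finite type}\label{appB}

In a chart at $p$, choose linear functions $z_1,\dots,z_n$ whose differentials span the annihilator of $T_p^{0,1}M$. Complete them by $w_1,\dots,w_{n-1}$ to a basis of the complex-valued linear functions. For $x$ near $p$, the formal Frobenius theorem gives a unique formal series $Z_x$ at $x$ which is annihilated by $T^{0,1}M$ and equals $z-z(x)$ on $w=w(x)$. Its coefficients depend continuously on $x$. By Borel's lemma, it is the Taylor series of a formal embedding at $x$.

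D'Angelo~\cite{DA82} proved that if a smooth real hypersurface in $\cc^n$ has type $\Delta<\infty$ at a point, then its type is at most $2\Delta^{n-1}$ at all nearby points. We transfer this to abstract structures.

\begin{lemma}\label{open}
The points of finite type form an open subset of $M$.
\end{lemma}

\begin{proof}
Let $M$ have type $\Delta$ at $p$, and fix an integer $l>2\Delta^{n-1}$. Write $z=(z',z_n)$. After a polynomial change of coordinates depending continuously on $x$, the image of $Z_x$ is defined by
\[
r_x=\RE z_n-\Psi_x(z',\ov{z'},\IM z_n)=0,
\]
where $d\Psi_x(0)=0$ and $\Psi_x(z',0,0)=O(|z'|^{l+1})$. Let $P_x$ be the Taylor polynomial of degree $l$ of $\Psi_x(z',\ov{z'},0)$. It depends continuously on $x$.

Suppose that $r_x\circ\gamma$ vanishes to order at least $j$, where $j\leq l\operatorname{ord}\gamma$. The purely holomorphic terms show that $\operatorname{ord}\gamma_n\geq j$. Then $P_x\circ\gamma$ also vanishes to order at least $j$. The converse is clear. Hence $M$ at $x$ and the hypersurface $\RE z_n=P_x$ at $0$ have the same value of $\min(\text{type},l)$.

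Suppose now that points $x_j$ of infinite type converge to $p$. Take bump functions $\chi_j$ with disjoint supports in $(0,\infty)$, such that $\chi_j=1$ near $2^{-j}$. After replacing $x_j$ by a rapidly convergent subsequence, the equation
\[
\RE z_n=P_p+\sum_j\chi_j(\IM z_n)(P_{x_j}-P_p)
\]
defines a smooth hypersurface, and the sum is flat at $0$. This hypersurface has type $\Delta$ at $0$, and type at least $l$ at the points $(0,2^{-j}i)$. This contradicts D'Angelo's theorem.
\end{proof}

\end{document}
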